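# Equations of nilpotent conjugacy classes of the classical groups, and Pappas's flatness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give explicit generators for the ideal of the closure of every nilpotent conjugacy class of $GL_n$ in every characteristic, and of $O_n$ and $Sp_n$ in every characteristic other than 2. For $O_n$ and $Sp_n$ the result is new already over $\mathbb C$. The same tools prove Pappas's conjecture on ramified unitary local models for every odd prime and every signature.

## 1. Introduction

Let $k$ be an algebraically closed field and $V=k^n$. We treat two cases.

* **Linear case:** $G=GL(V)$, in any characteristic.
* **Form case:** $\operatorname{char}k\ne2$, the space $V$ has a nondegenerate bilinear form with Gram matrix $Q=\epsilon Q^T$, where $\epsilon=\pm1$, and $G$ is its isometry group $O(V)$ or $Sp(V)$.

Let $\mathcal O\subset\mathfrak g=\operatorname{Lie}G$ be the nilpotent $G$-orbit of Jordan type $\lambda=(\lambda_1\ge\lambda_2\ge\cdots)$. Put $\ell=\lambda_1$ and $r_i=\sum_a\max(\lambda_a-i,0)$. Thus $r_i=\operatorname{rk}X^i$ for $X\in\mathcal O$, and $r_\ell=0$. By Gerstenhaber and Hesselink [He],
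$$\overline{\mathcal O}=\{X\in\mathfrak g:\operatorname{rk}X^i\le r_i\text{ for all }i\}\tag{1}$$
as a set. The minors expressing these rank conditions do not generate a radical ideal in general. The problem is to find equations that do.

Let $J\subset k[\mathfrak g]$ be the ideal generated by the coefficients whose vanishing expresses the following conditions.

**(T)** For $0\le j<n$, every minor of $z-X$ of size $n-j$ is divisible by $z^{\lambda_{j+1}+\lambda_{j+2}+\cdots}$.

**(P)** (Form case only.) For each $1\le i\le\ell$ with $(-1)^i\epsilon=-1$, every principal Pfaffian of the alternating matrix
$$S_i(z)=\sum_{a=0}^{n}QX^{i+2a}z^{-a-1}$$
has a pole of order at most $r_i/2$ at $z=0$.

**Theorem A.** *$J$ is the ideal of all polynomials vanishing on $\overline{\mathcal O}$.*

**Theorem B.** *Let $\operatorname{char}k\neq2$ and $2s\le n$. The scheme of symmetric $n\times n$ matrices defined by*
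$$X^2=0,\qquad \det(z-X)=z^n,\qquad \textstyle\bigwedge^{s+1}X=0$$
*is reduced. Consequently, Pappas's wedge local model for a ramified unitary group at self-dual level is flat for every odd residue characteristic and every signature.*

### Previous results

*Type A, characteristic 0.* Generators were conjectured by De Concini–Procesi [DP] and Tanisaki [T]; the equations (T) are Tanisaki's. Weyman [W1] proved these conjectures, and Huang [Hu] found minimal generators.

*Type A, characteristic $p$.* The closures are normal [D]. Equations were known for special classes, notably square-zero classes [S, W2] and the varieties $\{X^e=0\}$. The latter case was a conjecture of Pappas and Rapoport, proved by Muthiah–Weekes–Yacobi [MWY].

*Types B, C, D.* To my knowledge, equations were known only for special families, even over $\mathbb C$. These include the nilpotent cone [K], small orbits such as the minimal one, the subregular orbit [B], and the Richardson orbits treated by Johnson–Sommers [JS].

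*Local models.* Pappas [P, §4] formulated the conjecture and proved it for signature $(n-1,1)$. Luo [Lu] recently proved it for signature $(r,s)$ when $r>s$ and $p\ge 2s-1$. Luo also announces, without details, a different strategy using invariant theory.

Theorem A treats all classes at once. Theorem B removes both of Luo's restrictions.

For a very even partition, the $O(V)$-class is a union of two $SO(V)$-orbits. Theorem A gives the ideal of the union of their closures, and I do not separate the two. Every other nilpotent adjoint orbit of classical type is covered individually. The generators are not claimed to be minimal.

**Example.** The Pfaffians are needed even for symplectic groups. Take $\lambda=(3,3,1^6)$ in $\mathfrak{sp}_{12}$. The equations (T) of degree at most 4 have $j\le1$, so they also vanish on the class $(3^4)$. The $4\times4$ Pfaffians of $QX^2$ have degree 4 and vanish on $\mathcal O$, but they do not all vanish on $(3^4)$.

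### Method

Kamnitzer–Muthiah–Weekes–Yacobi [KMWY] prove reducedness of affine Grassmannian slices by writing the equations as pole bounds on minors and then *padding by zero*. This moves the problem to a larger rank, where Weyman's theorem answers it.

We also use pole bounds, and a similar padding in the Kraft–Procesi construction [KP1, KP2] of $\overline{\mathcal O}$ itself. Once its auxiliary spaces are padded, the Kraft–Procesi equations can be solved for any $X$ over any ring, in particular over $k[\mathfrak g]/J$. It remains to find the relations among invariants that padding loses, and to show that the pole bounds imply them.

The use of good filtrations follows Donkin [D]. Comparing invariants in small and large dimension is also Zubkov's method [Z] for relations among quiver invariants. Weyman's theorem is not used.

## 2. Tools from invariant theory

For an alternating matrix $a$, let $\operatorname{Pf}_I(a)$ be its principal Pfaffian on the index set $I$, with $\operatorname{Pf}_\emptyset=1$. For alternating $a,b$ we use the classical identities
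$$\det(1-ab)=\Big(\sum_I\operatorname{Pf}_I(a)\operatorname{Pf}_I(b)\Big)^2,\qquad \operatorname{Pf}_I(g^Tag)=\sum_{I'}\det(g_{I',I})\operatorname{Pf}_{I'}(a).\tag{2}$$

### 2.1 Good filtrations

Let $H$ be a product of general linear, orthogonal and symplectic groups, the last two only in characteristic $\neq 2$. Call an $H$-module *good* if, as an $H^\circ$-module, it has a filtration by dual Weyl modules $\nabla(\nu)$. Our modules are graded with finite-dimensional pieces, and we argue degree by degree. We use the following standard facts; see [J, II.4], [M], [Br] and [G].

**(G1)** Tensor products of good modules are good. So is the quotient of a good module by a good submodule. Good modules have no higher cohomology, so a surjection with good kernel is surjective on $H$-invariants. (The order of $H/H^\circ$ is invertible in $k$.)

**(G2)** Restriction from $GL(W)$ to a Levi subgroup, to $O(W)$ or to $Sp(W)$ preserves goodness. Hence a good $GL(W)$-module is good for $H$ whenever $W$ is a sum of natural modules of factors of $H$, their duals, and trivial modules.

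**(G3)** Let $K$ be connected reductive, with maximal unipotent subgroup $U$. For a finite-dimensional $K$-module $N$, put $e(N)=\sum_\nu\dim (N^U)_\nu\cdot\dim\nabla(\nu)$. Then $\dim N\le e(N)$, with equality if and only if $N$ is good.

Let $D$ be the ring of polynomial functions of a matrix $\Gamma$ of one of three kinds. Each kind comes with a group $K$ and equivariant maps $\delta_d:E_d\to D$.

1. $\Gamma\in\operatorname{Hom}(W,W')$ and $K=GL(W)\times GL(W')$. Here $E_d=\bigwedge^dW\otimes\bigwedge^dW'^*$, and $\delta_d$ gives the $d$-minors.
2. $\Gamma$ is an alternating form on $W$ and $K=GL(W)$. Here $E_d=\bigwedge^{2d}W$, and $\delta_d$ gives the $2d$-Pfaffians.
3. $\Gamma$ is a symmetric form on $W$ and $K=GL(W)$. Here $E_d=\bigwedge^{2d}(W\otimes k^2)$, and $\delta_d$ gives the $2d$-Pfaffians of $\left(\begin{smallmatrix}0&\Gamma\\-\Gamma&0\end{smallmatrix}\right)$. The nonzero ones are, up to sign, the $d$-minors of $\Gamma$.

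Let $I_s\subset D$ be the ideal of functions vanishing on the matrices of rank at most $s$ (at most $2s$ for kind 2).

**Lemma 1.** *$D$ and $I_s$ are good. The multiplication map $\bigoplus_{d>s}E_d\otimes D\to I_s$ is surjective with good kernel.*

*Proof.* Suppose $\varphi:N\to N'$ is surjective on $U$-invariants and $N$ is good. Then
$$\dim N=e(N)=e(\ker\varphi)+e(N')\ge\dim\ker\varphi+\dim N'\ge\dim N.$$
By (G3), $\varphi$ is surjective, and both $N'$ and $\ker\varphi$ are good.

Let $\Delta_d$ be the leading principal $d$-minor, or the leading $2d$-Pfaffian for kind 2. It is irreducible and is the image of a $U$-invariant vector of the good module $E_d$. By Gaussian elimination, the locus where all $\Delta_d$ are nonzero is a single Borel orbit. A nonzero Borel semi-invariant has no zero on that orbit, so it is a scalar times a monomial in the $\Delta_d$.

Thus $D^U$ is spanned by these monomials, and $I_s^U$ by those involving some $d>s$. Apply the first paragraph to $\bigoplus E_{d_1}\otimes\dots\otimes E_{d_m}\to D$, and then to the map in the statement. ∎

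**Lemma 2.** *Let $\mu:M\to\mathfrak m$ be an equivariant homogeneous quadratic map of $H$-modules. Suppose that $k[M]$ and $k[\mathfrak m]$ are good and that the coordinates of $\mu$ form a regular sequence. Then every invariant in the ideal $(\mu)\subset k[M]$ has the form $\Phi(m,\mu(m))$, where $\Phi\in k[M\oplus\mathfrak m]^H$ and $\Phi(m,0)=0$.*

*Proof.* Let $\mathfrak n\subset k[\mathfrak m]$ be the ideal of the origin. Regularity gives $\operatorname{Tor}_j^{k[\mathfrak m]}(k[M],k)=0$ for $j>0$. The normalized bar complex therefore gives an equivariant exact sequence
$$\cdots\to k[M]\otimes\mathfrak n^{\otimes2}\to k[M]\otimes\mathfrak n\to(\mu)\to0.$$
Give the generators of $k[\mathfrak m]$ degree 2. The sequence is then finite in each degree, and the terms $k[M]\otimes\mathfrak n^{\otimes j}$ are good. By (G1) and induction from the left, all kernels are good. Hence $(k[M]\otimes\mathfrak n)^H\to(\mu)^H$ is surjective. ∎

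The bar complex matters here because the terms of the Koszul complex need not be good in small characteristic.

### 2.2 Invariants of quivers

Consider a quiver with a vector space at each vertex, and let $M$ be its representation space. One vertex space $V_0$ is *frozen*. Let $H$ be the product, over the other vertices, of the general linear groups (linear case) or of the isometry groups of given forms (form case).

A *path* is a composable product of arrows, of their adjoints in the form case, and of constant endomorphisms of $V_0$. Identity maps count as paths. Let $\mathcal W$ be a direct sum of vertex spaces.

**(I1)** $k[M]^H$ is generated by the entries of paths from $V_0$ to $V_0$ and the characteristic-polynomial coefficients of closed paths avoiding $V_0$.

**(I2)** In the linear case, the $k[M]^H$-module $(\operatorname{End}(\bigwedge^d\mathcal W)\otimes k[M])^H$ is spanned by the elements $\bigwedge^db$, where the blocks of $b$ are linear combinations of paths.

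In the form case, the $k[M]^H$-module $(\bigwedge^{2d}\mathcal W\otimes k[M])^H$ is spanned by the elements $\sum_{|I|=2d}\operatorname{Pf}_I(b)e_I$. Here the $e_I$ are the standard basis vectors, and $b$ is a bivector whose blocks, viewed as linear maps using the forms, are linear combinations of paths.

These are special cases of Lopatin's theorem [Lo, Theorem 1], which extends work of Donkin and Zubkov and holds in the characteristics we allow. It says that quiver invariants of products of groups $GL,O,Sp,SL$ are generated by characteristic-polynomial coefficients of closed paths and by partial linearizations of Pfaffians of block matrices of paths between the $SL$-vertices and their duals.

To deduce (I1) and (I2), first regard $V_0$ as a sum of copies of a one-dimensional vertex with group $GL_1$ or $O_1$. This adds no invariance condition, because a common scalar at all vertices acts trivially on the modules in question. This gives (I1).

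For (I2) in the form case, view a covariant as an alternating multilinear function of $2d$ vectors. Treat these vectors as arrows from a new vertex with group $SL_{2d}$. The only generators of positive degree at most $2d$ in the vectors are the partial linearizations of a single $2d\times2d$ Pfaffian. They span the same space as the stated elements. In the linear case, use a source and a sink with group $SL_d$; the Pfaffian then becomes a $d\times d$ determinant.

## 3. The Kraft–Procesi complete intersection

A *chain* is a sequence of spaces $V_0=V,V_1,\dots,V_\ell$. In the form case, $V_i$ carries a nondegenerate form of sign $(-1)^i\epsilon$. Write $G(V_i)$ and $\mathfrak g(V_i)$ for the corresponding group and Lie algebra.

Let $M$ be the space of tuples
$$A_i:V_{i-1}\to V_i,\qquad B_i:V_i\to V_{i-1}\qquad(1\le i\le\ell).$$
In the form case we require $B_i=A_i^*$, where $(Av,v')=(v,A^*v')$. Note that $A_i^{**}=-A_i$. Put
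$$H=\prod_{i=1}^\ell G(V_i),\qquad \mathfrak m=\bigoplus_{i=1}^{\ell-1}\mathfrak g(V_i),\qquad \mu=(A_iB_i-B_{i+1}A_{i+1})_{1\le i<\ell}:M\to\mathfrak m.$$
By Lemma 1, (G1) and (G2), both $k[M]$ and $k[\mathfrak m]$ are good.

The *small chain* is the one with $\dim V_i=r_i$. The next result is due to Kraft and Procesi in characteristic 0; see [D, XS] for this construction in positive characteristic. We include a uniform proof.

**Proposition 3.** *For the small chain, the coordinates of $\mu$ form a regular sequence, the scheme $Z=\mu^{-1}(0)$ is reduced, and $B_1A_1\in\overline{\mathcal O}$ on $Z$.*

*Proof.* On $Z$, the matrix $X=B_1A_1$ satisfies $X^i=B_1\cdots B_iA_i\cdots A_1$. So $X\in\overline{\mathcal O}$ by (1).

*The open part.* Let $Z^\circ$ be the open subset where $X\in\mathcal O$. It maps onto $\mathcal O$. Indeed, given $X$, take $V_i=X^iV$, take $A_i=X$, and let $B_i$ be the inclusion. In the form case use the forms $(X^iv,X^iv')_i=(v,X^iv')$.

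On $Z^\circ$ every $A_i$ is surjective, so $H$ acts freely. Surjectivity of $A_i$ also makes the differential of $(A_i,B_i)\mapsto A_iB_i\in\mathfrak g(V_i)$ surjective. In the form case, this differential is $c-c^*$ with $c=A_i(\delta A_i)^*$ arbitrary. Solving successively for $i=\ell-1,\dots,1$ shows that $d\mu$ is surjective.

Since $V_\ell=0$, we have $\dim\mathfrak m=\dim H$. Thus $Z^\circ$ is smooth of dimension $\dim M-\dim H$. The fibres of $Z^\circ\to\mathcal O$ are $H$-stable, so
$$\dim\mathcal O\le\dim M-2\dim H.\tag{3}$$

*One edge.* Let $L$ be the space of pairs $(A,B)$ on the $i$-th edge, with the action of $K=G(V_{i-1})\times G(V_i)$. Let $x,y$ be nilpotent, with orbits $\mathcal O_x,\mathcal O_y$, and put $L_{x,y}=\{BA=x,\ AB=y\}$. We claim that, when this set is nonempty,
$$2\dim L_{x,y}\le\dim L-\dim\mathcal O_x-\dim\mathcal O_y.\tag{4}$$

There are finitely many $K$-orbits of pairs with $BA$ nilpotent. In the linear case this is the graded Jordan normal form. In the form case, let $g$ be a linear isomorphism between two pairs. Then $g^*g$ is a self-adjoint automorphism of the first pair. It has a square root $h$ that is a polynomial in $g^*g$, and $gh^{-1}$ is an isometric isomorphism. So finiteness follows from the linear case.

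Stabilizers in $K$ are smooth. They are unit groups of algebras, or unitary groups of algebras with involution, where the Cayley transform applies. Hence $\dim Kq=\dim\mathfrak kq$ for $q\in L$, where $\mathfrak k=\operatorname{Lie}K$.

The form $\omega((A,B),(A',B'))=\operatorname{tr}(BA'-B'A)$ on $L$ is nondegenerate. For $q=(A,B)$ and $(a,b)\in\mathfrak k$,
$$\omega\big((a,b)q,(A',B')\big)=\operatorname{tr}\big(a(BA'+B'A)\big)-\operatorname{tr}\big(b(A'B+AB')\big).$$
So $\mathfrak kq$ is orthogonal to $T_qL_{x,y}$. By finiteness we can choose $q\in L_{x,y}$ with $\dim(Kq\cap L_{x,y})=\dim L_{x,y}$. Then
$$\dim Kq=\dim L_{x,y}+\dim\mathcal O_x+\dim\mathcal O_y,\qquad \dim Kq+\dim L_{x,y}\le\dim L.$$
This proves (4).

*The boundary.* Stratify $Z$ by the orbits of the nilpotent matrices $Y_0=X$ and $Y_i=A_iB_i$. Let these orbits have dimensions $d_0,\dots,d_\ell$, so $d_\ell=0$. By (4), the stratum has dimension at most
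$$\sum_{i=0}^\ell d_i+\frac12\Big(\dim M-\sum_{i=1}^\ell(d_{i-1}+d_i)\Big)=\frac{\dim M+d_0}{2}.$$
Outside $Z^\circ$ we have $d_0<\dim\mathcal O$. By (3), the bound is then less than $\dim M-\dim H$.

Every component of $Z$ has dimension at least $\dim M-\dim H$. So $Z^\circ$ is dense, and $Z$ is a generically smooth complete intersection. It is therefore reduced. ∎

## 4. Padding by zero

Say that a chain $(V_i')$ *contains* $(V_i)$ if each $V_i$ is given as a direct summand of $V_i'$, orthogonal in the form case. Extending maps by zero gives inclusions $M\subset M'$ and $\mathfrak m\subset\mathfrak m'$, with $\mu'|_M=\mu$.

**Lemma 4.** *The restrictions $k[M']^{H'}\to k[M]^H$ and $k[M'\oplus\mathfrak m']^{H'}\to k[M\oplus\mathfrak m]^H$ are surjective.*

*Proof.* Each generator in (I1) is the restriction of the generator given by the same path. For the second map, add a loop at each vertex $1\le i<\ell$, and use that $\mathfrak g(V_i)$ is an equivariant direct summand of $\operatorname{End}(V_i)$. ∎

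We now describe the kernel of the first map. For $1\le i\le\ell$ define:

| $G(V_i)$ | $P_i$ | $s_i$ |
|---|---|---|
| general linear | $k$ | $r_i$ |
| symplectic | $k$, with its symmetric form | $r_i/2$ |
| orthogonal | $k^2$, with its symplectic form | $r_i$ |

In the form case, $V_i\otimes P_i$ is always symplectic.

Let $w_0$ be a sum of terms $\gamma\otimes c$, where $\gamma$ is a closed path at $i$ containing at least one arrow and $c\in\operatorname{End}(P_i)$. A *loop operator at $i$* is $w=w_0$ in the linear case, and $w=w_0+w_0^*$ in the form case. Put
$$\chi_w(u)=\begin{cases}\det(1-uw)&\text{in the linear case,}\\ \det(1-uw)^{1/2}&\text{in the form case.}\end{cases}$$
The square root is the power series with constant term 1.

A *relation at $i$* is the coefficient of $u^d$ in some $\chi_w$, with $d>s_i$. The same formula defines an invariant function for every chain, compatibly with padding.

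**Proposition 5.** *Let $(V_i')$ contain the small chain $(V_i)$. Every element of $k[M']^{H'}$ that vanishes on $M$ lies in the ideal generated by the relations.*

*Proof.* Shrink the spaces one at a time. At each step restriction is surjective by Lemma 4, and relations lift to relations. So it suffices to treat two chains that differ only at one vertex $i$, where $V_i'$ is replaced by $V_i$ of dimension $r_i$.

Put $W=V_{i-1}\oplus V_{i+1}$, with $V_{\ell+1}=0$. The arrows at $i$ form maps
$$\alpha=(A_i,B_{i+1}):W\to V_i',\qquad \beta=(B_i,A_{i+1}):V_i'\to W.$$
Let $\Gamma$ be $\beta\alpha$ in the linear case, and the form $(\alpha v,\alpha v')$ on $W$ in the form case. Let $D$ be the corresponding ring from Lemma 1. Let $N$ be the coordinate ring of the remaining edges, and put $H''=\prod_{j\ge1,\,j\ne i}G(V_j)$.

By (I1), with $W$ frozen, the $G(V_i')$-invariants of the arrows at $i$ are generated by the entries of $\Gamma$. The possible values of $\Gamma$ are exactly those of rank at most $\dim V_i'$. Hence, for a suitable $s'$,
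$$k[M']^{G(V_i')}=(D/I_{s'})\otimes N,\qquad k[M]^{G(V_i)}=(D/I_{s_i})\otimes N.$$

Let $g\in k[M']^{H'}$ vanish on $M$. Since $I_{s'}\otimes N$ is good for $H''$, we can lift $g$ to $(D\otimes N)^{H''}$. The lift lies in $(I_{s_i}\otimes N)^{H''}$. By Lemma 1, (G1) and (G2), it lifts further to $\bigoplus_{d>s_i}(E_d\otimes D\otimes N)^{H''}$. Therefore
$$g=\sum_{d>s_i}\delta_d(c_d),\qquad c_d\in(E_d\otimes k[M'])^{H'},$$
where $\delta_d$ is evaluated at $\Gamma$ and extended $k[M']$-linearly. It suffices to treat the spanning elements $c_d$ given by (I2).

In the linear case, $c_d=\bigwedge^db$. Then $\delta_d(c_d)=\operatorname{tr}\bigwedge^d(\Gamma b)$ is the coefficient of $u^d$ in $\det(1+u\,\alpha b\beta)$. This is a relation.

In the form case, put $\tilde\alpha=\alpha\otimes1_{P_i}$, and let $\Omega$ be the Gram matrix of $V_i'\otimes P_i$. Then
$$\delta_d(c_d)=\sum_{|I|=2d}\operatorname{Pf}_I(b)\operatorname{Pf}_I(\tilde\alpha^T\Omega\tilde\alpha).$$
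By (2), this is the coefficient of $u^d$ in $\det(1-uw)^{1/2}$, where $w=\tilde\alpha b\tilde\alpha^T\Omega$. The operator $w$ is self-adjoint, and its blocks are combinations of closed paths containing arrows. So it is a loop operator, with $w_0=w/2$, and again we obtain a relation. ∎

## 5. Proof of Theorem A

Call a matrix of Laurent series in $z$ *$r$-bounded* if all its minors have pole order at most $r$. Call an alternating matrix *$s$-Pf-bounded* if all its principal Pfaffians have pole order at most $s$.

The first property is preserved by adding a power series matrix, and by multiplying by one. By (2), the second is preserved by $a\mapsto g^Tag$ for a power series matrix $g$. Both are unchanged by a substitution $z\mapsto\phi(z)$ with $\phi\in zk[[z]]$ and $\phi'(0)\ne0$.

### 5.1 The equations hold on $\mathcal O$

Let $X\in\mathcal O$. Condition (T) follows from the Smith normal form of $z-X$.

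For (P), let $X_i$ be the restriction of $X$ to $X^iV$. It is nilpotent of size $r_i$. By Jacobi's formula for the minors of an inverse, $(z-X_i^2)^{-1}$ is $r_i$-bounded. The matrix $S_i(z)$ is obtained from it by multiplying on both sides by constant matrices, so it is also $r_i$-bounded. The square of a principal Pfaffian is a minor, and (P) follows.

Thus $J\subset I(\overline{\mathcal O})$.

### 5.2 Consequences of the equations

From now on let $R=k[\mathfrak g]/J$, and let $X\in\mathfrak g\otimes R$ be the universal matrix. By (T), $\det(z-X)=z^n$, so $X^n=0$. The determinant of a polynomial in $X$ depends only on the characteristic polynomial of $X$. Hence
$$\det(1-u\phi(X))=1\qquad\text{for all }\phi\in xk[[x]].\tag{5}$$

**Lemma 6.** *Let $1\le i\le\ell$, and let $\phi\in xk[[x]]$ with $\phi'(0)\ne0$.*

*(a) The matrix $X^i(z-\phi(X))^{-1}$ is $r_i$-bounded.*

*(b) In the form case, if $(-1)^i\epsilon=-1$, then $QX^i(z-\phi(X^2))^{-1}$ is $(r_i/2)$-Pf-bounded.*

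*Proof.* By (T) and Jacobi's formula, the $j$-minors of $(z-X)^{-1}$ have pole order at most $\lambda_1+\dots+\lambda_j\le ij+r_i$. So $z^i(z-X)^{-1}$ is $r_i$-bounded. The matrix $X^i(z-X)^{-1}$ differs from it by a polynomial matrix, so it is $r_i$-bounded too.

Write $\phi(z)-\phi(x)=(z-x)h(z,x)$, where $h$ is a unit of $k[[z,x]]$. After the substitution $z\mapsto\phi(z)$, the matrix in (a) becomes $h(z,X)^{-1}X^i(z-X)^{-1}$. This proves (a).

For (b), choose $h^{-1/2}\in k[[z,x]]$ and put $g=h^{-1/2}(z,X^2)$. Then $g^TQ=Qg$. After the same substitution, the matrix in (b) becomes $g^TS_i(z)g$. Now apply (P). ∎

### 5.3 A point of the padded scheme

We construct a chain $(V_i')$ containing the small chain, and a point $q\in M'(R)$ such that
$$\mu'(q)=0,\qquad B_1A_1=X.\tag{6}$$

In the linear case, take $V_i'=V$, $A_i=X$ and $B_i=1$.

In the form case, take $V_i'=V_{i-1}'\otimes k^2$, where $k^2$ has symplectic basis $e_1,e_2$. Starting from $Y_0=X$, define
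$$A_iv=v\otimes e_1+\tfrac12Y_{i-1}v\otimes e_2,\qquad Y_i=A_iA_i^*.$$
Then $(A_iv,A_iv')=(v,Y_{i-1}v')$, so $A_i^*A_i=Y_{i-1}$. This gives (6).

In both cases $\dim V_i'\ge r_i$, so the small chain embeds in $(V_i')$.

**Proposition 7.** *Every relation vanishes at $q$.*

*Proof.* Fix $i$. Evaluate all arrows at $q$, and put $Y_i=A_iB_i$, $C=A_i\cdots A_1$ and $C'=B_1\cdots B_i$. By (6),
$$Y_iC=CX,\qquad C'C=X^i.$$
A closed path at $i$ that avoids $V_0$ equals a power of $Y_i$, again by (6). A closed path that meets $V_0$ equals $C\xi C'$ for some matrix $\xi$ over $R$. So a loop operator takes the form
$$w=f(Y_i)+C\xi C',\qquad f\in x\operatorname{End}(P_i)[x],\quad \xi\in\operatorname{End}(V\otimes P_i)\otimes R.\tag{7}$$

In the form case, $C^*=C'$ and $C'^*=(-1)^iC$. Averaging (7) with its adjoint, we may assume
$$f(-x)^*=f(x),\qquad \xi^*=(-1)^i\xi.\tag{8}$$

We show that $\chi_w(1/z)$ has pole order at most $s_i$ for every $w$ of this form. Each coefficient of $\chi_w$ depends polynomially on the coefficients of $f$, which lie in $k$. So we may take $f$ in a dense open subset of the allowed polynomials of any fixed large degree.

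Repeated use of $\det(1-ab)=\det(1-ba)$ gives $\det(1-uf(Y_i))=\det(1-uf(X))$, and then
$$\det(1-w/z)=\det\big(1-f(X)/z\big)\,\det\big(1-\xi X^i(z-f(X))^{-1}\big).\tag{9}$$

*Linear case.* We may assume $f'(0)\neq0$. The first factor in (9) is 1 by (5). The second is an $R$-linear combination of minors of $X^i(z-f(X))^{-1}$. Lemma 6(a) gives the bound.

*Form case.* Let $\tilde Q$ be the Gram matrix of $V\otimes P_i$. It has sign $-(-1)^i$. By (8), the matrices
$$\eta=\xi\tilde Q^{-1},\qquad \Theta=\tilde QX^i(z-f(X))^{-1}$$
are alternating. By (2), the second factor in (9) has square root $\sum_I\operatorname{Pf}_I(\eta)\operatorname{Pf}_I(\Theta)$, whose constant term is 1. It therefore suffices to show that the first factor is 1 and that $\Theta$ is $s_i$-Pf-bounded.

Suppose $V_i$ is symplectic. Then $P_i=k$, and (8) says that $f(x)=\phi(x^2)$. We may assume $\phi'(0)\ne0$. Apply (5) and Lemma 6(b).

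Suppose $V_i$ is orthogonal. Then $P_i=k^2$, and (8) says that
$$f(x)=a(x^2)\cdot 1+x\,b(x^2),$$
where $a$ is scalar, $a(0)=0$, and $b(y)\in\mathfrak{sl}_2[y]$. We may assume $\det b(0)\ne0$. By Hensel's lemma, $b=g\operatorname{diag}(c,-c)g^{-1}$ with $g\in SL_2(k[[y]])$ and $c\in k[[y]]^\times$.

Put $\phi(x)=a(x^2)+xc(x^2)$, so that $\phi'(0)\neq0$. The operator $g(X^2)$ is an isometry of $V\otimes P_i\otimes R$, and
$$f(X)=g(X^2)\operatorname{diag}\big(\phi(X),\phi(-X)\big)g(X^2)^{-1}.$$
By (5), the first factor in (9) is 1. Moreover, $\Theta$ is congruent over $R$ to the alternating matrix
$$\begin{pmatrix}0&QT_-\\-QT_+&0\end{pmatrix},\qquad T_\pm=X^i(z-\phi(\pm X))^{-1}.$$
Its nonzero principal Pfaffians are, up to sign, minors of $QT_+$. By Lemma 6(a), they have pole order at most $r_i=s_i$. ∎

### 5.4 Conclusion

Let $F\in I(\overline{\mathcal O})$. By Proposition 3, the invariant $F(B_1A_1)$ on the small chain lies in $(\mu)$. By Lemma 2,
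$$F(B_1A_1)=\Phi(m,\mu(m))$$
for an invariant $\Phi$ with $\Phi(m,0)=0$.

By Lemma 4, $\Phi$ extends to an invariant $\Phi'$ for the chain of §5.3. Subtracting $\Phi'(m,0)$, we may assume $\Phi'(m,0)=0$. The invariant
$$F(B_1A_1)-\Phi'(m,\mu'(m))\in k[M']^{H'}$$
vanishes on $M$. By Propositions 5 and 7, it vanishes at $q$. By (6), its value at $q$ is $F(X)\in R$. Hence $F\in J$, and Theorem A is proved. ∎

## 6. Proof of Theorem B

### 6.1 Reducedness

Let $H=O_s$ act on the space $M$ of $s\times n$ matrices. Let $\mathfrak m$ be the space of symmetric $s\times s$ matrices, and put $\mu(A)=AA^T$ and $Z=\mu^{-1}(0)$.

The rank $j$ locus of $Z$ fibres over the variety of isotropic $j$-planes in $k^n$. Its dimension is
$$js+j(n-j)-j(j+1)/2.$$
Passing from $j-1$ to $j$ increases this by $n+s-3j+1$, which is positive for $j\le s$. For $j=s$ it equals $\dim M-\dim\mathfrak m$, and $d\mu$ is surjective there. So $Z$ is a reduced complete intersection in which the rank $s$ locus is dense.

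Let $\mathcal N$ be the set of symmetric matrices with $X^2=0$ and rank at most $s$. The map $A\mapsto A^TA$ sends $Z$ onto $\mathcal N$. Indeed, write $X\in\mathcal N$ as $A^TA$ with $A$ of full row rank. Then $X^2=0$ forces $AA^T=0$, and we pad $A$ with zero rows.

Let $F$ vanish on $\mathcal N$. By Lemma 2, $F(A^TA)=\Phi(A,AA^T)$, where $\Phi(A,Y)$ is invariant and $\Phi(A,0)=0$. By (I1), $\Phi$ is a polynomial in:

* the entries of $A^TY^mA$, for $m\ge0$;
* the characteristic-polynomial coefficients $\sigma_j(Y^m)$, for $j,m\ge1$.

Since $\Phi(A,0)=0$, we may assume that every monomial has a factor with $m\ge1$.

Substitute $Y=AA^T$ and write $X=A^TA$. The generators become the entries of $X^{m+1}$ and the $\sigma_j(X^m)$. So, modulo the entries of $X^2$ and the $\sigma_j(X)$, the polynomial $F$ is congruent to one vanishing on all matrices $A^TA$. These are all the symmetric matrices of rank at most $s$. By Lemma 1, their ideal is generated by the $(s+1)$-minors. This proves reducedness.

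If $n=2s$, the minors are redundant. The other equations give $(1+uX)^{-1}=1-uX$ and $\det(1+uX)=1$. By Jacobi's formula, each $(s+1)$-minor of $1+uX$ is, up to sign, an $(s-1)$-minor of $1-uX$. So its coefficient of $u^{s+1}$ vanishes.

### 6.2 Flatness

The passage from reducedness to flatness is due to Pappas [P, §4]. We recall it for completeness.

Let $E/E_0$ be a ramified quadratic extension of $p$-adic fields, with $p$ odd. Choose a uniformizer $\pi$ with $\pi^2=\pi_0\in E_0$. Let $\Lambda$ be a self-dual hermitian lattice of rank $n=r+s$, with $r\ge s$, and let $\Pi$ denote multiplication by $\pi$ on $\Lambda$.

Flatness may be checked after faithfully flat base change. So we work over $O_E$, with algebraically closed residue field $k$, and assume that $\Lambda$ has an orthonormal basis $(e_j)$. The associated alternating $O_{E_0}$-form on $\Lambda$ has symplectic basis $(e_j,\Pi e_j)$.

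The wedge local model $M^\wedge$ parametrizes $\Pi$-stable Lagrangian subbundles $\mathcal F\subset\Lambda\otimes_{O_{E_0}}\mathcal O_S$ with
$$\det(z-\Pi|_{\mathcal F})=(z-\pi)^s(z+\pi)^r.$$
When $r\ne s$, one also requires $\bigwedge^{s+1}(\Pi+\pi)=0$ and $\bigwedge^{r+1}(\Pi-\pi)=0$ on $\mathcal F$.

Let $x_0$ be the point $\mathcal F=\Pi k^n$ of the special fibre. Near $x_0$, write $\mathcal F=\{Xv+\Pi v\}$. This is Lagrangian and $\Pi$-stable exactly when $X=X^T$ and $X^2=\pi_0$, and then $\Pi$ acts on it by $X$. By §6.1, the special fibre of this chart is the reduced scheme $\mathcal N$.

The additive group of symmetric matrices $b$ acts on the special fibre by
$$v+\Pi v'\mapsto v+\Pi(v'+bv).$$
Given a point $\mathcal F$, choose $b$ nondegenerate on the projection of $\mathcal F$ to $k^n$. Then $(cb)\cdot\mathcal F\to x_0$ as $c\to\infty$. So every nonempty closed invariant subset contains $x_0$. It follows that the whole special fibre is reduced, and that each of its components meets the chart.

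By §6.1 and Witt's theorem, the rank $s$ matrices form one dense $O_n$-orbit in $\mathcal N$. One of them lifts to an $O_E$-point of the chart: take the direct sum of $-\pi\cdot1_{r-s}$ and $s$ blocks
$$\begin{pmatrix}1&c\\c&-1\end{pmatrix},\qquad c^2=\pi_0-1.$$
Since $O_n$ is smooth, they all lift. Thus the special fibre lies in the closure of the generic fibre.

Finally, let $\mathcal T$ be the ideal of $\pi$-power torsion in the structure sheaf of $M^\wedge$. It vanishes at every point of the special fibre, which is reduced, so $\mathcal T\subset(\pi)$. Hence $\mathcal T=\pi\mathcal T$, and therefore $\mathcal T=0$. So $M^\wedge$ is flat. ∎
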